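\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{assA}{Assumption (A)}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\tD}{\widetilde D}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{Two-species annihilation with Coulomb forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

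\begin{document}
\maketitle

\begin{abstract}
We study Brownian particles of charges $\pm1$ in dimension three, which interact through the Coulomb force (smoothed at short distance) and annihilate in pairs of opposite signs. The initial positions are independent and uniform, and the volume is sent to infinity first. For uncharged random walks, the two species are known to separate, and the density decays like $t^{-3/4}$. We prove that a Coulomb force of any strength prevents this separation. For every initial density, the density at large times lies between $c/t$ and $C/t$, and a typical ball much smaller than the diffusion length contains both species at a density of order $1/t$. This establishes the decay exponent predicted in the physics literature.
\end{abstract}

\noindent{\bf Key words or phrases:} Annihilating diffusions, Coulomb gas, segregation, entropy production.

\section{Introduction}

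In the reaction $A+B\to\emptyset$, two families of particles diffuse in $d$-dimensional space, and two particles of different families may disappear when they meet. For equal initial densities, the law of mass action reads
\begin{equation}\label{massaction}
\dot n_\pm=-k\,n_+n_-,\qquad\text{so that}\qquad n_\pm(t)\sim\frac1{kt}.
\end{equation}
This prediction is wrong for $d<4$ when the initial positions are independent. A region of diameter $\sqrt t$ initially holds an excess of about $t^{d/4}$ particles of one family, and this excess cannot be removed before time $t$. Space thus breaks into domains occupied by a single species, and the density decays like $t^{-d/4}$. This phenomenon, called segregation, was discovered in \cite{OZ,TW} and proved for random walks by Bramson and Lebowitz \cite{BL1,BL2}.

In many of the examples behind this model (ions in a gas, electrons and holes, monopoles and antimonopoles), the two families carry opposite charges. An excess then creates a field which tends to remove it. On the other hand, the gas conducts less and less as it disappears, so the outcome is not obvious.

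In this paper we consider the charged system in dimension three. The particles follow the equations
\begin{equation}\label{sde}
\dd X_i=q_i\sum_jq_jF(X_i-X_j)\,\dd t+\sqrt2\,\dd B_i,\qquad q_i=\pm1,
\end{equation}
where $F$ is a smoothed Coulomb force, and opposite charges annihilate at a rate $\lambda(X_i-X_j)$ of finite range. We prove that in the thermodynamic limit, for $t$ large,
\begin{equation}\label{intro1}
\frac ct\le n_\pm(t)\le\frac Ct ,
\end{equation}
and that, for a ball $B$ of radius $t^{9/20}\ll\sqrt t$ and some $p>0$,
\begin{equation}\label{intro2}
\P\big(\text{one of the two species has density less than $\delta/t$ in $B$}\big)\le C\delta^p .
\end{equation}
No smallness is required of the initial density, the charge or the reaction rate, and the constants do not depend on the initial density. The main results are \eqref{intro2} and the lower bound in \eqref{intro1}. The upper bound serves as an a priori estimate.

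\subsection{Previous related works}

The charged problem has been discussed in physics since the eighties, see \cite{TW,Oht} and the references in \cite{IK}. The closest works to ours are those of Ginzburg, Radzihovsky and Clark \cite{GRC} and of Rutenberg \cite{Rut}. In \cite{GRC}, the exponent $1$ is obtained for Coulomb systems in dimension $d>2$ from a closure which neglects the fluctuations of the total density. The paper \cite{Rut} relies on scaling arguments.

The rigorous results that we know of are of two kinds.
\begin{itemize}
\item For uncharged walks, the order of the density and the spatial structure are determined in \cite{BL1,BL2}. These proofs use the fact that the difference of the two densities follows the heat equation on average, which is lost here.
\item For signed Coulomb particles in the plane, well-posedness and a mean-field limit are studied in \cite{MPS,MT}. A continuum limit for annihilating charges on the line is proved in \cite{MPP}. These works do not address the behaviour at large times in a large volume.
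\end{itemize}

We borrow several ideas. Entropy production is used to produce local averaging as in \cite{GPV}, and it is bounded from below by the cell method for the dilute Bose gas \cite{LY}. The divergence of a Coulomb field being local, Liouville's theorem is an efficient tool for Coulomb flows: see \cite{CPPR}, and \cite{SV} for a universal $1/t$ bound in a one-species continuum model. Nonlinear functions of a mollified density are handled by commutator estimates in the spirit of \cite{DL}.

\subsection{Content of the paper}

Our guide is the formal equation
\[
\partial_tu_\pm=\Delta u_\pm\mp\dv(u_\pm E)-ku_+u_-,\qquad \dv E=\beta(u_+-u_-),
\]
whose positive solutions satisfy
\begin{equation}\label{guide}
\frac{\dd}{\dd t}\int u_+^{-p}\le\int u_+^{-p}\big[(1+p)\beta u_+-\big((1+p)\beta-pk\big)u_-\big].
\end{equation}
For small $p$ the coefficient of $u_-$ is negative. Negative charges do destroy the positive ones, but they also attract them, and this shrinks the region where positive charges are rare. We neither assume nor prove that the particles follow this equation. We prove a version of \eqref{guide} for the particle system, with errors that are integrable up to infinite time.

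Section \ref{setup} introduces the model and Section \ref{entropy} gives the a priori estimate. The main theorem is stated in Section \ref{main}, where it is reduced to three propositions. The most delicate one bounds the rate of annihilation inside depleted regions and is proved in Section \ref{loss}. Section \ref{voids} shows that depleted regions formed at early times cannot persist. Section \ref{conj} lists what remains open.

\section{Setup}\label{setup}

We fix two functions $\chi$ and $\lambda$ on $\mathbb R^3$, the shape of a charge and the reaction rate.

\begin{assA}
The functions $\chi$ and $\lambda$ are smooth, even, nonnegative and supported in the unit ball. Moreover $\chi(0)>0$, and $\chi\le C\lambda$ for some constant $C$.
\end{assA}

Set $\beta=\int\chi$ and $\Lambda=(\mathbb R/L\mathbb Z)^3$. Let $F=-\nabla V$, where $-\Delta V=\chi-\beta L^{-3}$ on $\Lambda$. The field $F$ is smooth and odd, and its components are harmonic outside the unit ball. The standard bound on the Green function of the torus gives $|F(x)|\le C(1+|x|)^{-2}$ uniformly in $L$.

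At time $0$ we place $N_+$ positive and $N_-$ negative particles independently and uniformly in $\Lambda$, where
\[
N_\pm/L^3\to n_0\in(0,\infty)\qquad\text{as }L\to\infty .
\]
The living particles follow \eqref{sde}, and each pair of opposite signs is removed at rate $\lambda(X_i-X_j)$. We write $\mu^\pm_t$ for the sum of the Dirac masses at the living particles of sign $\pm$. We set $\mu=\mu^++\mu^-$ and $E=F*(\mu^+-\mu^-)$, so that
\begin{equation}\label{divE}
\dv E=\chi*(\mu^+-\mu^-)-\beta(N_+-N_-)L^{-3}.
\end{equation}
The densities are $n_\pm(t)=L^{-3}\E[\mu^\pm_t(\Lambda)]$ and $n=n_++n_-$.

\begin{rem}
The amplitudes of $\chi$ and $\lambda$ are arbitrary, so the choice of a unit diffusivity is no restriction. Our results extend to Poisson initial data by conditioning on $N_\pm$.
\end{rem}

\subsection{Notations and general convention}

Unless otherwise stated, the constants $c,C$ depend only on $\chi$ and $\lambda$, and $a\lesssim b$ means $a\le Cb$. We always work on a bounded time interval and then take $L$ large. The symbol $o(1)$ refers to $L\to\infty$; the last term of \eqref{divE} is an example. For a random function $w$ on $\Lambda$ we set
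\[
\av{w}=L^{-3}\,\E\int_\Lambda w,\qquad \|w\|^2=\av{|w|^2}.
\]

Let $\dd\omega$ be the measure on configurations which equals Lebesgue measure divided by $k_+!\,k_-!$ on the sector with $k_\pm$ particles of sign $\pm$. The configuration at time $t$ has a density $f_t$ with respect to $\dd\omega$. It solves a finite triangular system of linear parabolic equations with smooth coefficients, so it is smooth, and it is positive on the accessible sectors for $t>0$. We set $D=I+P+R$, where
\[
I=\frac1{L^3}\int\frac{|\nabla f_t|^2}{f_t}\,\dd\omega,\quad
P=\frac1{L^3}\E\sum_{i\ne j,\,q_i=q_j}\chi(X_i-X_j),\quad
R=\frac1{L^3}\E\sum_{q_i=1,\,q_j=-1}\lambda(X_i-X_j).
\]

\subsection{A toolbox of useful results}

The first lemma is proved in Appendix \ref{apppairs}.

\begin{lemma}\label{pairs}
If $\Lambda$ is tiled by cubes $B$ of side $r\ge1$, then $\E\sum_B\mu(B)(\mu(B)-1)\lesssim r^3L^3D$. Consequently, for all $r\ge1$,
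\[
\E\,\#\{(i,j):\ i\ne j,\ |X_i-X_j|\le r\}\lesssim r^3L^3D .
\]
\end{lemma}

Fix a smooth radial probability density $\kappa$ supported in the unit ball. For $r\ge1$ set $\kappa_r=r^{-3}\kappa(\cdot/r)$, $E_r=\kappa_r*E$ and $\zeta(x)=(1+|x|)^{-2}\ind_{|x|\le2r}$. The mean value property gives $|F-\kappa_r*F|\lesssim\zeta$. We define $g=C_1\zeta^2$ and
\[
e(x)=C_1\sum_{j\ne k}\zeta(x-X_j)\zeta(x-X_k)+C_1\sum_j\frac{\ind_{|x-X_j|>2r}}{(1+|x-X_j|)^4},
\]
with $C_1$ so large that $\lambda\le g$ and, for every configuration,
\begin{equation}\label{alpha}
|E-E_r|^2(x)+\sum_j|F(x-X_j)|^2\le\alpha(x):=g*\mu(x)+e(x).
\end{equation}

\begin{lemma}\label{fields}
Let $1\le r\le\ell$ and $H(x)=\sup_{B(x,30\ell)}|\nabla E_r|$.
\begin{enumerate}
\item If $|w|\lesssim r^{-3}\ind_{B(0,Cr)}$, then $\|w*\mu\|^2\lesssim D+nr^{-3}$.
\item $\|H\|^2\lesssim(\ell/r)^3(D+nr^{-3})$.
\item $L^{-3}\E\sum_i|E-E_r|(X_i)\lesssim rD$.
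\item $\av e\lesssim r^2D+n/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For item 1, expand the square and use Lemma \ref{pairs}. As $E_r$ is a gradient, Plancherel's formula gives $\|\nabla^{j+1}E_r\|=\|\nabla^j\dv E_r\|$. By item 1, the square of this quantity is $\lesssim r^{-2j}(D+nr^{-3})$ for $j\le2$. Item 2 follows from the Sobolev embedding on the $O((\ell/r)^3)$ balls of radius $r$ needed to cover $B(x,30\ell)$. In item 3 the self-interaction vanishes because $F$ is odd, and we sum $\zeta(X_i-X_j)$ over dyadic distances with Lemma \ref{pairs}. Item 4 is obtained in the same way from $\zeta*\zeta(x)\lesssim(1+|x|)^{-1}\ind_{|x|\le4r}$.
\end{proof}

\paragraph{Mollified densities.}
Let $K(x)=c_0\ell^{-3}(1-|x|^2/\ell^2)_+^{30}$, normalized to have integral one, where $\ell\ge r$ may depend on time. Consider a family of positive particles with drifts $v_i$, and set $u=\sum_iK(\cdot-X_i)$. It\^o's formula shows that the drift of $u$ is $\Delta u-\dv(uE_r+J_1+J_2)$, with
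\begin{align*}
J_1(x)&=\sum_iK(x-X_i)\big(E_r(X_i)-E_r(x)+(\dot\ell/\ell)(x-X_i)\big),\\
J_2(x)&=\sum_iK(x-X_i)\big(v_i-E_r(X_i)\big).
\end{align*}
For a function $\vp$ of class $C^2$, and as long as no particle leaves the family, we get
\begin{equation}\label{ito}
\frac{\dd}{\dd t}\av{\vp(u)}=-\av{\vp''|\nabla u|^2}+\av{(\vp-u\vp')\dv E_r}+\av{\vp''\nabla u\cdot J_1}-\av{\vp'\dv J_2}+\av{\vp''J_3},
\end{equation}
where $J_3=\sum_i|\nabla K(\cdot-X_i)|^2$. In our applications, $v_i=E(X_i)$ for living particles and $v_i=E_r(X_i)$ for the others. Hence
\begin{equation}\label{J}
|J_1|\lesssim u\,(\ell H+|\dot\ell|),\qquad\av{|\dv J_2|}\lesssim(r/\ell)D,\qquad\av{J_3}\lesssim\av u\,\ell^{-5}.
\end{equation}

\paragraph{A tagged particle.}
Add a positive particle $X$ at a point $x$ to a configuration $Y_0$. Let $Y_s$ denote the other particles at time $s$; a superscript $Y$ means that a quantity is computed from them alone. We use three laws.
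\begin{itemize}
\item $\P_x$ is the true dynamics.
\item $\P^\circ_x$ is the same dynamics with all the jump clocks involving $X$ switched off.
\item Under $\Q_x$, the process $Y$ evolves as if $X$ were absent, and $\dd X=E_r^Y(X)\dd s+\sqrt2\,\dd B$.
\end{itemize}
Before a clock involving $X$ rings, $\P_x$ is obtained from $\P_x^\circ$ by killing at the total rate of these clocks. By Girsanov's theorem and \eqref{alpha}, $\P_x^\circ$ has a density with respect to $\Q_x$ up to time $s$ of the form
\begin{equation}\label{girsanov}
Z_s=\exp\big(\cM_s-\tfrac12[\cM]_s\big),\qquad\dd[\cM]_s\le\tfrac12\alpha^Y(X_s)\,\dd s,
\end{equation}
where $\cM$ is a continuous martingale.

\section{Study of the entropy production}\label{entropy}

\begin{theorem}\label{upper}{\bf (A priori estimate)}
There exists $t_*=t_*(n_0)$ such that, for every $T$ and all large $L$,
\[
\int_0^TD\lesssim1+n_0\qquad\text{and}\qquad n(t)+\int_t^TD\lesssim\frac1t\quad\text{for }t_*\le t\le T.
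\]
\end{theorem}

\begin{proof}
Let $\mathcal H=L^{-3}\int f_t\ln f_t\,\dd\omega$. The divergence of the drift in \eqref{sde} equals $\sum_{i\ne j}q_iq_j(\chi(X_i-X_j)-\beta L^{-3})$, and $\sum_{i\ne j}q_iq_j\le(N_+-N_-)^2$. Since $\chi\lesssim\lambda$, the motion contributes at most $-I-P+CR+o(1)$ to $\dot{\mathcal H}$. The jumps contribute
\[
-\frac1{L^3}\int\dd\omega\iint\lambda(x-y)f_t(\omega\cup\{x^+,y^-\})\ln\frac{f_t(\omega\cup\{x^+,y^-\})}{f_t(\omega)}\,\dd x\,\dd y\le-R\ln\frac R{\int\lambda},
\]
by Jensen's inequality.

The quantity $S=\mathcal H-n\ln(n/2)+n$ is the relative entropy per volume with respect to a Poisson law, so $S\ge0$. Set $\Psi=S+\gamma n$ with $\gamma\ge1$. As $\dot n=-2R$, we obtain
\[
\dot\Psi\le-D+(C-2\gamma)R-R\ln(R/n^2)+o(1)\le-D+C'e^{-2\gamma}n^2+o(1).
\]
Lemma \ref{pairs} with $r=L$ gives $n^2\lesssim D+o(1)$. We may thus fix $\gamma$ so that
\begin{equation}\label{psi}
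\dot\Psi\le-D/2+o(1).
\end{equation}

Now we bound $\Psi$ in terms of $D$. Tile $\Lambda$ by cubes of side $r\ge1$. When the occupation numbers $\mu^\pm(B)$ are given, the configuration ranges over a product of cubes, on which the logarithmic Sobolev inequality holds with constant $Cr^2$. This set has $\dd\omega$-measure $\prod_{B,\pm}r^{3\mu^\pm(B)}/\mu^\pm(B)!$, and its probability is at most one. Using $\ln k!\le k(k-1)$ and Lemma \ref{pairs}, we find
\[
\mathcal H\le Cr^2I+L^{-3}\E\sum_{B,\pm}\ln\big(\mu^\pm(B)!\big)-n\ln r^3\le Cr^3D-n\ln r^3.
\]
Since $n\ln(2/(nr^3))\le r^{-3}$, it follows that $\Psi\lesssim r^3D+r^{-3}+n$. Optimizing in $r$ gives $\Psi\lesssim D+\sqrt D+o(1)$. Therefore
\[
\dot\Psi\le-c\min(\Psi,\Psi^2)+o(1),\qquad\Psi(0)\lesssim n_0.
\]
This yields $n(t)\le\Psi(t)\lesssim1/t$ for $t_*\le t\le T$. The integrals of $D$ are bounded by integrating \eqref{psi}.
\end{proof}

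\section{Study of the depleted regions}\label{main}

\subsection{Results and organization of the proofs}

\begin{theorem}\label{thm}{\bf (Absence of segregation)}
Under Assumption (A), there exist $p,c,C>0$, depending only on $\chi$ and $\lambda$, such that the following holds for every $n_0>0$.
\begin{enumerate}
\item For each $\delta\in(0,1)$ there exists $t_1(n_0,\delta)$ such that, for $t\ge t_1$ and $\ell=t^{9/20}$,
\[
\limsup_{L\to\infty}\P\Big(\min_\pm\mu_t^\pm(B(0,\ell))\le\delta\ell^3/t\Big)\le C\delta^p.
\]
\item For all $t$ larger than some $t_2(n_0)$,
\[
\frac ct\le\liminf_{L\to\infty}n_\pm(t)\le\limsup_{L\to\infty}n_\pm(t)\le\frac Ct .
\]
\end{enumerate}
\end{theorem}

Item 2 follows from item 1 with a fixed small $\delta$, translation invariance and Theorem \ref{upper}. By symmetry it is enough to prove item 1 for $\mu^+$.

Let $K_t$ be the kernel $K$ with radius $t^{9/20}$, and let $U_t=K_t*\mu_t^+$. We measure depletion with the function
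\[
\vp(u)=\vp_m(u)=(1+u/m)^{-p},\qquad0<p\le1/2.
\]
It is convex and decreasing, and satisfies
\begin{equation}\label{phi}
(u+m)|\vp'|=p\vp,\qquad\vp'^2\le\vp''\le2(u+m)^{-2},\qquad\vp(u)\le A\vp(Au)\quad(A\ge1).
\end{equation}

We cut time into \emph{windows}. Let $\gep=1/200$. For a window $[t,t+\tau]$ with $t$ large, we use the scales
\begin{equation}\label{scales}
\ell=t^{90\gep},\quad\varrho=t^{89\gep},\quad r=t^{88\gep},\quad\bar\tau=t^{177\gep},\quad b=t^{-6\gep},
\end{equation}
and we require $\tau\le4\bar\tau$ and $t^{-1-\gep/4}\le m\le t^{-1}$. We set $\tD=D+t^{-2}$ and measure the errors in units of
\[
\cR=t^{1-\gep/2}\Big(\int_t^{t+\tau}D+\bar\tau\,\tD(t)\Big)\ge t^{-24\gep}.
\]

Let $\nu$ be the family of the positive particles alive at time $t$. A particle of $\nu$ which is annihilated during the window is continued, for bookkeeping only, by $\dd X_i=E_r(X_i)\dd s+\sqrt2\,\dd B_i$. We set $u_s=K_s*\nu_s$, so that $u_t=U_t$ and $u_s\ge U_s$. Finally,
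\[
h(x)=\frac{\mu(B(x,30\ell))}{|B(x,30\ell)|},\qquad G=\av{\vp''(u)|\nabla u|^2}.
\]
Lemma \ref{fields} and Theorem \ref{upper} give
\begin{equation}\label{sizes}
\|h\|^2\lesssim\tD,\qquad\|H\|^2\lesssim t^{6\gep}\tD,\qquad\av e\lesssim t^{176\gep}\tD.
\end{equation}

The first two propositions together are the counterpart of \eqref{guide}.

\begin{proposition}\label{motion}{\bf (Motion)}
Inside a window,
\[
\frac{\dd}{\dd s}\av{\vp(u)}+\tfrac12G+\beta\av{\vp(u)h}\lesssim(mt)^pt^{-1}+t^{1-\gep/2}\tD.
\]
\end{proposition}

\begin{proposition}\label{losses}{\bf (Annihilation)}
There is a constant $C_*$, which does not depend on $p$, such that
\[
\av{\vp(U_{t+\tau})-\vp(u_{t+\tau})}\le C_*\,p\int_t^{t+\tau}\av{\vp(u)h}\,\dd s+C\cR .
\]
\end{proposition}

Once they are proved, we fix $p=\min(1/2,\beta/(2C_*))$. Take $a_0\ge t_*$ large and set $a_{j+1}=a_j+a_j^{177\gep}$. Let $s_k$ be a point where $D$ is minimal on $[a_{2k},a_{2k+1}]$. The intervals $[s_k,s_{k+1}]$ are windows, and by Theorem \ref{upper} their errors satisfy
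\begin{equation}\label{sumR}
\sum_{j\ge k}\cR_j\lesssim s_k^{-\gep/2}.
\end{equation}
Here and below, sums run over the windows within the time horizon. For a nonincreasing sequence of admissible thresholds $m_k$, set $V_k=\av{\vp_{m_k}(U_{s_k})}$ and
\[
\cD_k=\frac12\int_{s_k}^{s_{k+1}}\big(G+\beta\av{\vp_{m_k}(u)h}\big)\dd s+\av{(\vp_{m_k}-\vp_{m_{k+1}})(U_{s_{k+1}})}\ge0.
\]
The two propositions give
\begin{equation}\label{recursion}
V_{k+1}+\cD_k\le V_k+C(m_ks_k)^p\,\frac{s_{k+1}-s_k}{s_k}+C\cR_k .
\end{equation}
It remains to find a late time at which $V_k$ is small.

\begin{proposition}\label{vanish}{\bf (Disappearance of the early voids)}
Take $m_k=s_k^{-1-\gep/4}$. For every $\eta>0$ and $k_0$ there exists $k_1=k_1(n_0,\eta,k_0)$ such that, for $L$ large, $V_k\le\eta$ for some $k\in[k_0,k_1]$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm} using the three propositions]
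Let $T$ be the time of interest. We stop the last window at $T$ and take
\[
m_k=\max\big(\delta/T,\ s_k^{-1-\gep/4}\big).
\]
The error terms in \eqref{recursion}, summed from $k_0$ onwards, are $\lesssim\delta^p+s_{k_0}^{-p\gep/4}$. Choose $k_0$ so that this is $\lesssim\delta^p$, and apply Proposition \ref{vanish} with $\eta=\delta^p$. For $T$ large, the two choices of $m_k$ agree up to the index $k_1$. Hence $\av{\vp_{\delta/T}(U_T)}\lesssim\delta^p$. On the event of item 1 for $\mu^+$, we have $U_T(0)\lesssim\delta/T$ and thus $\vp_{\delta/T}(U_T(0))\ge c$. We conclude by translation invariance.
\end{proof}

\subsection{Proof of Proposition \ref{motion}}

We apply \eqref{ito}. By \eqref{J}, \eqref{phi} and \eqref{sizes}, its last three terms are at most
\[
\tfrac14G+C\ell^2(\|H\|^2+t^{-2})+Cm^{-1}(r/\ell)D+Cm^{-2}t^{-1}\ell^{-5}\le\tfrac14G+Ct^{1-\gep/2}\tD.
\]
Let $w=\kappa_r*\chi/\beta$. Since $\vp\le\vp-u\vp'\le2\vp$,
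\[
\av{(\vp-u\vp')\dv E_r}\le3\beta\av{\vp(u)\,w*\mu^+}-\beta\av{\vp(u)\,w*\mu}+o(1).
\]
Let $w'$ be either $K_s$ or the uniform density on $B(0,30\ell)$, and let $\mu'$ be $\mu^+$ or $\mu$. We write
\[
(w-w')*\mu'=(w*\mu'-w'*w*\mu')-(w'*\mu'-w*w'*\mu')
\]
and move the outer convolutions onto $\vp(u)$. As $\|\nabla\vp(u)\|^2\le G$, item 1 of Lemma \ref{fields} gives
\begin{equation}\label{swap}
\big|\av{\vp(u)\,(w-w')*\mu'}\big|\lesssim\ell\,G^{1/2}\tD^{1/2}.
\end{equation}
At a cost $\frac14G+C\ell^2\tD$, we may therefore replace $w*\mu$ by $h$ and $w*\mu^+$ by $U_s\le u$. Finally $\av{\vp(u)u}\le m^p\av u^{1-p}\lesssim(mt)^p/t$. \qed

\section{Study of the annihilation term}\label{loss}

This section proves Proposition \ref{losses}. Time is counted from the beginning of the window, so that $s\in[0,\tau]$. No constant depends on $p$.

Theorem \ref{upper} bounds the total number of annihilations, but it does not say where they occur. We need a local bound, and we must also exclude that many neighbours die together.

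To this end, we give each pair of living particles an additional clock of rate $g(X_i-X_j)$, which has no effect on the dynamics. A particle becomes \emph{spent} the first time in the window that it is involved in such a ring or in an annihilation.

\subsection{Freezing the motion}

Let $c_s=c_s(z)$ solve $\dot c_s=E_r(s,c_s)$ with $c_0=z$. For a radius $a$, set
\[
\Xi_a(x)=\ell^{-3}\mu(B(x,a))+\ell^{-3}\int_{B(x,a)}e+\sup_{B(x,a)}|\nabla E_r| .
\]
We call $z$ \emph{good} if $\int_0^\tau\Xi_{30\ell}(s,c_s)\dd s<b/2$, and \emph{bad} otherwise. Let $\theta_z$ be the minimum of $\tau$ and the first time at which $\int_0^s\sup_{B(c_{s'},10\ell)}|\nabla E_r|\,\dd s'$ reaches $2b$. Up to time $\theta_z$ the Jacobian of the flow at $z$ lies in $[1/2,2]$, and $\theta_z=\tau$ if $z$ is good.

A particle $i$ of $\nu$ is \emph{tame} if
\[
\sup_{s\le\tau}\Big|X_i(s)-X_i(0)-\int_0^sE_r(X_i)\,\dd s'\Big|\le\varrho,
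\]
and \emph{wild} otherwise. Let $B=B(z,2\ell)$, and set
\[
\xi_s(z)=t^{-30\gep}\ell^{-3}\nu_0(B)+\ell^{-3}\#\{i\text{ wild}:\ X_i(0)\in B\text{ or }X_i(s)\in B(c_s,2\ell)\}.
\]
Finally, let $\cN(z)$ be the number of tame particles of $\nu$ which start in $B$ and are spent by time $\tau$, and let $M(z)=\ell^3(m+u_0(z))$. Note that $M\ge t^{1/3}$. In averages $\av\cdot$ of these quantities, the integration variable is $z$.

\begin{lemma}\label{freeze}
\begin{enumerate}
\item The set of bad points, and its image by $c_\tau$, have mean volume $\lesssim\cR L^3$.
\item We have $\av{\xi_s\ind_{s\le\theta_z}}\lesssim m\cR$. For $s\le\theta_z$,
\[
u_s(c_s)\lesssim u_0(z)+\xi_s(z)\qquad\text{and}\qquad u_0(z)\lesssim u_s(c_s)+\xi_s(z).
\]
\item There is $c_1>0$ such that, for $z$ good,
\[
\vp(U_\tau(c_\tau))-\vp(u_\tau(c_\tau))\lesssim p\,\vp(u_0)\frac{\cN}{M}+\ind_{\cN\ge c_1M}+\frac{\xi_\tau}m .
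\]
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Item 1.} Run the flow, forward from time $0$ or backward from time $\tau$, until the integral of $\Xi_{30\ell}$ reaches $b/2$. Until then the Jacobian lies in $[1/2,2]$. We use Markov's inequality for the term of $\Xi_{30\ell}$ containing $e$, and Chebyshev's inequality for the two others. The mean volume fraction is then at most a constant times
\[
b^{-1}\int_0^\tau\av e+b^{-2}\tau\int_0^\tau(\|h\|^2+\|H\|^2)\lesssim t^{195\gep}\int_0^\tau\tD\lesssim\cR.
\]

{\it Item 2.} We have $\varrho^2/\bar\tau=t^\gep$ and $r/\varrho=t^{-\gep}$. By item 3 of Lemma \ref{fields}, the mean number of wild particles per volume is $\lesssim e^{-ct^\gep}+t^{-\gep}\int_0^\tau D\lesssim m\cR$. The bound on $\xi_s$ follows.

Suppose that $s\le\theta_z$, and that a tame particle is within $2\ell$ of the flow line at time $0$ or at time $s$. Then $X_i-c$ varies by at most $2\varrho+20b\ell\le3\varrho$ on $[0,s]$. The function $(1-|x|^2)_+$ is Lipschitz, and the radius of $K_s$ varies by less than $\varrho$ in the window. Hence
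\begin{equation}\label{harnack}
K_s(x)\lesssim K_{s'}(x')+t^{-30\gep}\ell^{-3}\qquad\text{for }|x-x'|\le4\varrho\text{ and }s,s'\in[0,\tau].
\end{equation}
Summing over the particles gives the two inequalities.

{\it Item 3.} An annihilated tame particle which contributes to $u_\tau(c_\tau)$ is counted in $\cN$. Thus
\[
U_\tau(c_\tau)\ge u_\tau(c_\tau)-C\ell^{-3}\cN-C\xi_\tau,\qquad u_\tau(c_\tau)\ge cu_0(z)-\xi_\tau .
\]
If $\cN<c_1M$ and $\xi_\tau<c_1m$, with $c_1$ small, we get $m+U_\tau(c_\tau)\ge c(m+u_0(z))$. The claim then follows from convexity and \eqref{phi}. In the other cases we use $\vp\le1$.
\end{proof}

\subsection{Estimates for a tagged particle}

Fix $z$ and $Y_0$, and let $\varsigma$ be the time at which the tagged particle is spent. The additional clocks are included among the jump clocks in the definitions of $\P_x,\P_x^\circ,\Q_x$.

Let $c^Y$ be the flow line of $E^Y_r$ started at $z$. Let $\theta$ be the minimum of $\tau$ and the first time at which $\int_0^s\Xi^Y_{20\ell}(s',c^Y_{s'})\dd s'$ reaches $b$. Let $\theta'$ be the minimum of $\theta$ and the first time at which $|X-c^Y|=10\ell$. Set
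\[
\Gamma=\ell^{-3}\int_0^\theta\mu^Y_s(B(c^Y_s,20\ell))\,\dd s,\qquad\Gamma'=\ell^{-3}\int_0^\theta\int_{B(c^Y_s,20\ell)}e^Y\,\dd s,
\]
so that $\Gamma+\Gamma'\le b$. Let $M^Y=\ell^3(m+u_0^Y(z))$. Let $W_s$ be the indicator of the event that at least $c_1M^Y/4$ positive particles of $Y$ which started in $B$ are spent by time $s$. The variables $\theta$, $\Gamma$, $\Gamma'$ and $W$ depend only on $Y$ and its clocks. We define
\begin{align*}
\pi_1(x)&=\P_x(\varsigma\le\theta'),&\psi_1(x)&=\E_x[\Gamma+\Gamma';\,\varsigma>\theta]+e^{-t^\gep},\\
\pi_2(x)&=\P_x(\varsigma\le\theta',\,W_{\varsigma-}=1),&\psi_2(x)&=\E_x[b^{2/3}W_\theta+b^{1/3}\Gamma+b^{-1/3}\Gamma';\,\varsigma>\theta]+e^{-t^\gep}.
\end{align*}
Let $B'=B(z,\ell/2)$.

\begin{lemma}\label{cavity}
For $j=1,2$ we have $\int_B\pi_j\lesssim\int_{B'}\psi_j$. Moreover $\int_B\pi_j\lesssim b\ell^3$ and $\psi_j\lesssim b^{2/3}$.
\end{lemma}

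\begin{proof}
The tagged particle is spent at rate $\gamma_s=(g*\mu^Y+\lambda*\mu^{Y,-})(X_s)$. Write $e_s=e^Y(X_s)$ and $A_s=\int_0^s(\gamma+e)$. By \eqref{girsanov}, $\dd[\cM]\le\frac12\dd A$.

Under $\Q_x$, the law of $Y$ does not depend on $x$. Given $Y$ and the driving Brownian motion, the map $x\mapsto X_s$ is injective, and its Jacobian is at least $1/2$ when $s<\theta'$. Since $g$ and $\lambda$ have bounded integrals,
\begin{equation}\label{lebesgue}
\begin{gathered}
\int_B\E^\Q_x\Big[\int_0^{\theta'}(W\gamma+e)\,\dd s\Big]\dd x\lesssim\ell^3\,\E^\Q[W_\theta\Gamma+\Gamma'],\\
\int_B\E_x^\Q[A_{\theta'}]\,\dd x\lesssim\ell^3\,\E^\Q[\Gamma+\Gamma'].
\end{gathered}
\end{equation}

{\it From $\P_x$ to $\Q_x$.} The drift of $Z^2e^{-A}$ is at most $-\frac12Z^2e^{-A}\dd A$, while $Z^2e^{-A}\ge1+2\cM-\frac32A$. Therefore
\[
\E^\Q_x\int_0^{\theta'}Z^2e^{-A}\,\dd A\le3\,\E_x^\Q[A_{\theta'}].
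\]
Introduce one more clock, of rate $e_s$, and distinguish whether or not it rings before $\varsigma$. For any $C_0\ge1$, using $Z\le C_0+Z^2/C_0$, we obtain
\[
\pi_2(x)\le\E_x^\Q\int_0^{\theta'}Ze^{-A}(W\gamma+e)\,\dd s\le C_0\,\E^\Q_x\int_0^{\theta'}(W\gamma+e)\,\dd s+\frac3{C_0}\E_x^\Q[A_{\theta'}].
\]
The same holds for $\pi_1$ with $W$ replaced by $1$. We take $C_0=1$ for $\pi_1$ and $C_0=b^{-1/3}$ for $\pi_2$. By \eqref{lebesgue},
\begin{equation}\label{piQ}
\int_B\pi_1\lesssim\ell^3\,\E^\Q[\Gamma+\Gamma'],\qquad\int_B\pi_2\lesssim\ell^3\,\E^\Q\big[b^{-1/3}(W_\theta\Gamma+\Gamma')+b^{1/3}\Gamma\big].
\end{equation}

{\it From $\Q_x$ back to $\P_x$.} Let $\Phi\in[0,b]$ be a functional of $Y$ and its clocks up to time $\theta$. We have $\E_x[\Phi;\varsigma>\theta]\ge\E_x^\Q[\Phi Z_\theta e^{-A_\theta}]$. For $x\in B'$, Gronwall's lemma gives $\Q_x(\theta'<\theta)\lesssim e^{-c\ell^2/\bar\tau}$. Chebyshev's and Markov's inequalities give $\Q_x(Z_{\theta'}e^{-A_{\theta'}}<1/2)\lesssim\E^\Q_x[A_{\theta'}]$. We average over $x\in B'$ and use \eqref{lebesgue}:
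\[
\E^\Q[\Phi]\le\frac2{|B'|}\int_{B'}\E_x[\Phi;\varsigma>\theta]\,\dd x+Cb\,\E^\Q[\Gamma+\Gamma']+Ce^{-ct^{3\gep}}.
\]
Take first $\Phi=\Gamma+\Gamma'$, in which case the middle term is absorbed by the left-hand side. Then take $\Phi=W_\theta\Gamma+\Gamma'$. Together with \eqref{piQ} and $\Gamma\le b$, this proves the first claim. The others follow from $\pi_2\le\pi_1$, \eqref{piQ} and $\Gamma+\Gamma'\le b$.
\end{proof}

Lemma \ref{cavity} concerns a uniformly distributed starting point. The Fisher information allows us to pass to the true law. For a positive particle $i$, let $Y^i$ be the configuration at the beginning of the window with $i$ removed.

\begin{lemma}\label{transfer}
Let $0\le a(z,Y_0)\le(m\ell^3)^{-1}$. With sums running over positive particles, we have for $j=1,2$
\[
\Big\langle\sum_{X_i(0)\in B}a(z,Y^i)\,\pi_j(X_i(0),Y^i)\Big\rangle\lesssim\Big\langle\sum_{X_i(0)\in B'}a(z,Y^i)\,\psi_j(X_i(0),Y^i)\Big\rangle+\cR .
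\]
\end{lemma}

\begin{proof}
Fix $z$ and $Y_0$. Let $y(x)=f_t(Y_0\cup\{x^+\})^{1/2}$, and let $\bar y$ be its mean on $B$. The Sobolev inequality reads $\|y-\bar y\|^2_{L^6(B)}\lesssim\int_B|\nabla y|^2$. By Lemma \ref{cavity} and $\pi_j\le1$, the $L^{3/2}(B)$ norms of $\pi_j$ and $\psi_j$ are $\lesssim b^{2/3}\ell^2$. H\"older's inequality, used twice, and Lemma \ref{cavity} give
\begin{align*}
\int_By^2\pi_j&\lesssim\bar y^2\int_{B'}\psi_j+b^{2/3}\ell^2\int_B|\nabla y|^2\\
&\lesssim\int_{B'}y^2\psi_j+b^{2/3}\ell^2\int_B|\nabla y|^2 .
\end{align*}
Multiply by $a$, integrate with respect to $\dd\omega(Y_0)$ and average over $z$. The last term contributes at most a constant times $b^{2/3}\ell^2I(t)/m=t^{-\gep}\bar\tau I(t)/m\le\cR$.
\end{proof}

\subsection{Proof of Proposition \ref{losses}}

We attach an index $i$ to the variables of the previous subsection when the tagged particle is $i$. Removing one particle changes $E_r$ by $O(r^{-2})$ and $\nabla E_r$ by $O(r^{-3})$, and it can only decrease $\mu$ and $e$. Note that $\tau r^{-2}\ll\ell$ and $\tau r^{-3}\ll b$. By Gronwall's lemma, the flow lines $c^{Y^i}$ and $c$ thus stay within distance $\ell$ up to time $\min(\varsigma_i,\theta_i)$. This has two consequences.
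\begin{itemize}
\item[(a)] If $z$ is good and $i$ is counted in $\cN(z)$, then $\varsigma_i\le\theta_i'$.
\item[(b)] If $\varsigma_i>\theta_i$, then $\theta_i\le\theta_z$, and
\[
\Gamma_i\lesssim\int_0^{\theta_z}h(s,c_s)\,\dd s,\qquad\Gamma'_i\lesssim\int_0^{\theta_z}\ell^{-3}\int_{B(c_s,30\ell)}e\,\dd s .
\]
\end{itemize}
We also have $M/2\le M^{Y^i}\le M$ and $\vp(u_0)\le\vp(u_0^{Y^i})\le2\vp(u_0)$ at $z$. Finally $\nu_0(B')\lesssim M$, because $K_0\ge c\ell^{-3}$ on $B(0,\ell/2)$.

\medskip
{\it The main term.} Apply Lemma \ref{transfer} with $j=1$ and $a=\vp(u^Y_0(z))/M^Y$. Using (a), (b) and \eqref{sizes}, we get
\begin{equation}\label{claim1}
\Big\langle\vp(u_0)\frac\cN M\ind_{\rm good}\Big\rangle\lesssim\Big\langle\vp(u_0)\int_0^{\theta_z}h(s,c_s)\,\dd s\Big\rangle+\cR .
\end{equation}
By item 2 of Lemma \ref{freeze} and \eqref{phi}, we have $\vp(u_0(z))\lesssim\vp(u_s(c_s))+\min(1,\xi_s/m)$ for $s\le\theta_z$. We change variables along the flow and apply the Cauchy--Schwarz inequality to the second term. The right-hand side of \eqref{claim1} is then at most a constant times
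\begin{equation}\label{claim1bis}
\int_0^\tau\av{\vp(u)h}+\cR^{1/2}\int_0^\tau\|h\|+\cR\lesssim\int_0^\tau\av{\vp(u)h}+\cR,
\end{equation}
since $(\int_0^\tau\|h\|)^2\lesssim\tau\int_0^\tau\tD\lesssim\cR$. The choice $a=1/M^Y$ gives in the same way
\begin{equation}\label{claim1ter}
\av{\ind_{\rm good}\,\cN/M}\lesssim\bar\tau/t+\cR .
\end{equation}

\medskip
{\it Collective losses.} Suppose that $z$ is good and $\cN\ge c_1M$. List the particles counted in $\cN$ in the order in which they are spent; at most two are spent at the same time. At least $c_1M/2$ of them satisfy $W^i_{\varsigma_i-}=1$. By (a),
\[
\ind_{\rm good}\ind_{\cN\ge c_1M}\lesssim\sum_{X_i(0)\in B}\frac1{M^{Y^i}}\ind\{\varsigma_i\le\theta_i',\ W^i_{\varsigma_i-}=1\}.
\]
We apply Lemma \ref{transfer} with $j=2$ and $a=1/M^Y$. If $W^i_{\theta_i}=1$, then at least $c_1M/8$ particles of $\nu$ starting in $B$ are spent, and each of them is either counted in $\cN$ or wild. Hence
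\[
W^i_{\theta_i}\lesssim\ind_{\rm bad}+\ind_{\rm good}\,(\cN/M+\xi_\tau/m).
\]
By (b), Lemma \ref{freeze}, \eqref{claim1ter} and \eqref{sizes},
\begin{equation}\label{claim2}
\av{\ind_{\rm good}\ind_{\cN\ge c_1M}}\lesssim b^{1/3}\,\bar\tau/t+b^{-1/3}\int_0^\tau\av e+\cR\lesssim\cR .
\end{equation}

To conclude, we integrate $\vp(U_\tau)-\vp(u_\tau)$ over $\Lambda$. On the image of the bad points we bound it by $1$ and use item 1 of Lemma \ref{freeze}. On the rest we change variables to $z$ and use items 2 and 3 of that lemma, together with \eqref{claim1}, \eqref{claim1bis} and \eqref{claim2}. \qed

\section{Disappearance of the early voids}\label{voids}

We now prove Proposition \ref{vanish}. The idea is that a void which persisted would shelter an additional particle forever.

A \emph{tracer} is a point which moves in the field of the system without acting on it:
\[
\dd X=E_{r(s)}(s,X)\,\dd s+\sqrt2\,\dd B .
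\]
Here $r(\cdot)\ge1$ is deterministic and piecewise constant. The function $\alpha$ of \eqref{alpha} is taken with the current value of $r$. Given the system and the path $B$, this equation defines a flow of diffeomorphisms of $\Lambda$. We write $\Q$ for the law obtained when $X_0$ is uniform and independent of the rest.

\begin{lemma}\label{mortal}
For all $a,q>0$ there exists $T=T(n_0,a,q)$ such that, for $L$ large and any choice of $r(\cdot)$,
\[
\Q\Big(\int_0^T\alpha(s,X_s)\,\dd s\le a\Big)<q .
\]
\end{lemma}

\begin{proof}
Suppose that this probability is at least $q$. Stop the martingale $\cM$ of \eqref{girsanov} when the integral exceeds $a$, and apply Chebyshev's inequality. We find an event of probability at least $q/2$ on which the integral is at most $a$ and $\cM_T\ge-\sqrt{a/q}$. Since $\lambda\le g$, a true particle added at a uniform position survives up to time $T$ with probability at least
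\[
(q/2)\exp\big(-\sqrt{a/q}-2a\big).
\]
The enlarged system is our model with $N_++1$ positive particles. By exchangeability and Theorem \ref{upper}, the survival probability is $\lesssim1/(n_0T)$. This is a contradiction for $T$ large.
\end{proof}

The next lemma says that tracers reach most of the space at a bounded cost in a bounded time. It is proved in Appendix \ref{appreach}.

\begin{lemma}\label{reach}
For all $T_0,\eta>0$ there exists $a=a(n_0,T_0,\eta)$ with the following property. For $L$ large, there is a constant scale $r\in[1,a]$ such that, for each $s\le T_0$, the points of $\Lambda$ reached at time $s$ by a tracer trajectory satisfying
\[
\int_0^s\alpha(s',X_{s'})\,\dd s'\le a\qquad\text{and}\qquad\int_0^s|\dv E_r|(s',X_{s'})\,\dd s'\le a
\]
form a set of mean volume at least $(1-\eta)L^3$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{vanish}]
We may assume $\eta<1$. Let $\vartheta>0$ be small, depending on $\eta$. By increasing $k_0$, we may assume that the error terms in \eqref{recursion} sum to at most $\vartheta$ from $k_0$ onwards. Then $\sum_{j\ge k_0}\cD_j\le1+\vartheta$. It is thus enough to prove the following claim, and to iterate it at most $2+1/\vartheta$ times: for each $k\ge k_0$ there is $k'>k$, independent of $L$, such that for $L$ large
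\begin{equation}\label{alternative}
V_k\le\eta\qquad\text{or}\qquad\sum_{k\le j<k'}\cD_j\ge\vartheta .
\end{equation}

Suppose that both inequalities fail. On $[s_k,s_{k'}]$, let $r(\cdot)$ be the scale \eqref{scales} of the current window. Let $v$ solve
\[
\partial_sv=\Delta v-\dv(vE_r)-\hat\alpha v,\qquad v(s_k)=1,\qquad\text{where }\hat\alpha=\alpha+|\dv E_r| .
\]
This is the density of tracers killed at rate $\hat\alpha$. It is adapted. The maximum principle gives $0\le v\le1$, and the energy identity gives $\int\|\nabla v\|^2\dd s\le1/2$. Inside a window, the computation leading to \eqref{ito} now yields
\begin{multline*}
\frac{\dd}{\dd s}\av{v\vp(u)}=-2\av{\nabla v\cdot\nabla\vp(u)}-\av{v\vp''|\nabla u|^2}-\av{v(\hat\alpha\vp+u\vp'\dv E_r)}\\
+\av{\nabla(v\vp')\cdot J_1}-\av{v\vp'\dv J_2}+\av{v\vp''J_3}.
\end{multline*}
The last term is nonnegative. By \eqref{J}, \eqref{phi} and \eqref{sizes},
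\begin{equation}\label{weighted}
-\frac{\dd}{\dd s}\av{v\vp(u)}\lesssim\|\nabla v\|\big(G+t^{1-\gep/2}\tD\big)^{1/2}+G+\av{\hat\alpha\vp(u)}+t^{1-\gep/2}\tD .
\end{equation}

Let us bound $\av{\hat\alpha\vp(u)}$. We have $\hat\alpha\le g*\mu+e+\beta w*\mu+o(1)$, with $w=\kappa_r*\chi/\beta$. For $|x-x'|\le4r$, the inequality \eqref{harnack} implies
\[
\vp(u(x))\lesssim\vp(u(x'))+\min(1,\xi'(x')/m),\qquad\text{where }\xi'(x')=t^{-30\gep}\ell^{-3}\nu_s(B(x',2\ell)).
\]
Around each particle, we integrate $x$ against $g$ and $x'$ against $w$. By the Cauchy--Schwarz inequality,
\[
\av{\vp(u)\,g*\mu}\lesssim\av{\vp(u)\,w*\mu}+t^{-14\gep}\tD^{1/2}.
\]
With \eqref{swap}, \eqref{sizes} and $\tD^{1/2}\le t\tD$, we conclude that
\[
\av{\hat\alpha\vp(u)}\lesssim\av{\vp(u)h}+G+t^{1-\gep/2}\tD.
\]

At the end of a window, replacing $u$ by $U$ increases $\av{v\vp}$. Lowering $m_j$ to $m_{j+1}$ decreases it by at most $\cD_j$. We sum \eqref{weighted} over the windows and use the Cauchy--Schwarz inequality in time. For $\vartheta$ small,
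\[
\av{v(s_{k'})}\ge V_k-C\sqrt\vartheta\ge\eta/2 .
\]
Hence the points from which a tracer started at time $s_k$ satisfies $\int_{s_k}^{s_{k'}}\alpha\le\ln(4/\eta)$ have mean volume at least $\eta L^3/4$.

On $[0,s_k]$ we use the scale given by Lemma \ref{reach}, applied with $T_0=a_{2k+1}$ and $\eta/8$. The set of that lemma and the set just found intersect in a set of mean volume at least $\eta L^3/8$. Along the corresponding trajectories, the Jacobian of the flow on $[0,s_k]$ is at most $e^a$. Therefore
\[
\Q\Big(\int_0^{s_{k'}}\alpha(s,X_s)\,\dd s\le a+\ln(4/\eta)\Big)\ge e^{-a}\eta/8 .
\]
The number $a$ depends neither on $k'$ nor on $L$. For $k'$ large this contradicts Lemma \ref{mortal}, which proves \eqref{alternative}.
\end{proof}

\section{Conjectures}\label{conj}

Theorem \ref{thm} gives the order of the density but not its amplitude. It does not assert that the local densities of the two species are equal, and \cite{GRC} suggests that charge fluctuations remain relevant.

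One case is special. When $\lambda=2\chi$, the uniform density is stationary for an isolated pair of opposite charges, even in a uniform external field. This leads us to expect \eqref{massaction} with Langevin's constant $k=2\beta$.

\begin{conjecture}
If $\lambda=2\chi$, then $\lim_{t\to\infty}\lim_{L\to\infty}t\,n_\pm(t)=1/(2\beta)$ for every $n_0>0$.
\end{conjecture}

We have not treated point charges, nor constructed the dynamics in infinite volume. Our argument does not apply in dimension two, where a ball of radius $\sqrt t$ should contain only a bounded number of particles.

\appendix

\section{Proof of Lemma \ref{pairs}}\label{apppairs}

Choose $a\in(0,1)$ such that $\chi,\lambda\ge c$ on $B(0,a)$. With $y=\sqrt{f_t}$,
\begin{equation}\label{bose}
L^3D\gtrsim\int\Big(\sum_i|\nabla_iy|^2+\sum_{i<j}\ind_{|x_i-x_j|\le a}\,y^2\Big)\dd\omega .
\end{equation}
Let $B'$ be a cube of side $r'\ge a/2$, and let $x'\in B'$. For any function $y$ on $B'$ with mean $\bar y$, the Sobolev inequality $\|y-\bar y\|_{L^6}\lesssim\|\nabla y\|_{L^2}$ gives $\bar y^2\lesssim\int_{B'}|\nabla y|^2+\int_{B'\cap B(x',a)}y^2$. With the Poincar\'e inequality, we deduce
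\begin{equation}\label{twobody}
\int_{B'}|\nabla y|^2+\int_{B'\cap B(x',a)}y^2\gtrsim r'^{-3}\int_{B'}y^2 .
\end{equation}

Split the integral \eqref{bose} according to the cube of the tiling which contains each particle. Consider a cube with $N\ge2$ particles. Let $j$ be the largest integer with $j^3\le N/2$, so that $j^3\ge N/16$.
\begin{itemize}
\item If $r/j\ge a/2$, divide the cube into $j^3$ subcubes and split the integral again. One can form at least $(N-j^3)/2\ge N/4$ disjoint pairs of particles sharing a subcube. We apply \eqref{twobody} to one coordinate of each pair.
\item Otherwise, divide it into $j'^3$ subcubes, with $j'=\lceil2r/a\rceil\le j$. These have diameter at most $a$, and at least $N^2/(4j'^3)$ pairs share a subcube.
\end{itemize}
In both cases, the particles of the cube contribute at least $cN^2r^{-3}\int y^2$. Summing over the cubes proves the first claim. The second follows by averaging over the translates of a tiling whose side is between $10r$ and $20r$, or by using a single cube if $r>L/20$. \qed

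\section{Proof of Lemma \ref{reach}}\label{appreach}

In this appendix the constants may depend on $n_0$ and $T_0$. Theorem \ref{upper} gives $\int_0^{T_0}D\lesssim1$. We first show that, for each $\eta'>0$, there is a scale $r$, bounded uniformly in $L$, such that
\begin{equation}\label{excess}
\int_0^{T_0}\av{(|\dv E_r|-3\beta n_0)_+}\,\dd s\le\eta' .
\end{equation}

Let $A$ be large. For a dyadic $\ell\ge A$, set $r=\ell/A$ and $u_\pm=K*\mu^\pm$, where $K$ has the constant radius $\ell$. Define
\[
\delta_\ell^2=\int_0^{T_0}\Big(\ell^2\|\nabla u_+\|^2+\ell^2\|\nabla u_-\|^2+\|\dv E_r-\beta(u_+-u_-)\|^2\Big)\dd s .
\]
Apart from the $o(1)$ term in \eqref{divE}, the three functions appearing here are obtained from $\mu^\pm$ by Fourier multipliers bounded by $C_A\min(\ell|\xi|,(\ell|\xi|)^{-10})$. The sum over $\ell$ of the squares of these bounds is at most $C_A'(1+|\xi|^2)^{-4}$. The function $(1+|\xi|^2)^{-2}$ is the Fourier transform of a multiple of $e^{-|x|}$. By Plancherel's formula and item 1 of Lemma \ref{fields}, the sum of $\delta_\ell^2$ over the first $J$ dyadic scales is at most $C''_A+o(1)$. One of them therefore satisfies $\delta_\ell^2\le2C''_A/J$.

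Take a convex function $\Phi$ of class $C^2$, with $\Phi=0$ on $[0,2n_0]$ and $\Phi'=1$ on $[3n_0,\infty)$. Then $\Phi(u)\ge(u-3n_0)_+$, and $\Pi(u)=u\Phi'(u)-\Phi(u)$ is nondecreasing with values in $[0,3n_0]$. We apply \eqref{ito} to $\Phi(u_+)$, and to $\Phi(u_-)$ with $E$ replaced by $-E$. Annihilations can only decrease these quantities. The two terms containing $\dv E_r$ add up to
\[
-\av{(\Pi(u_+)-\Pi(u_-))\dv E_r}\le3n_0\|\dv E_r-\beta(u_+-u_-)\| .
\]
By \eqref{J}, the other positive terms are $\lesssim\sum_\pm\ell\|\nabla u_\pm\|\,\|H\|+D/A+\ell^{-5}$, and $\|H\|^2\lesssim A^3(D+1)$. At time $0$, a variance computation gives $\av{\Phi(u_\pm)}\lesssim\ell^{-3}$. Hence
\[
\sup_{s\le T_0}\av{\Phi(u_+)+\Phi(u_-)}\lesssim A^{3/2}\delta_\ell+A^{-1}.
\]
Moreover,
\[
(|\dv E_r|-3\beta n_0)_+\le\beta\Phi(u_+)+\beta\Phi(u_-)+|\dv E_r-\beta(u_+-u_-)| .
\]
Choosing first $A$ and then $J$ large proves \eqref{excess}.

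Now run the tracer flow backward from time $s$, and stop a trajectory when $\int|\dv E_r|$ reaches $a'=3\beta n_0T_0+1$. Until then the Jacobian lies between $e^{-a'}$ and $e^{a'}$. A stopped trajectory has collected at least $1$ from the integrand of \eqref{excess}. The stopped points therefore have mean volume at most $e^{a'}\eta'L^3$, and we choose $\eta'=e^{-a'}\eta/2$.

Along the other trajectories, the mean of $\int\alpha$ is at most $e^{a'}\int_0^{T_0}\av\alpha$. This is bounded uniformly in $L$ by item 4 of Lemma \ref{fields}. Markov's inequality completes the proof. \qed

\end{document}
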